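\documentclass[12pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}

\title{A counterexample to Neuhauser's conjecture\\ on the multitype contact process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the multitype contact process, two species with birth rates $\beta_i$ and death rates $\delta_i$ compete for the sites of a lattice. Neuhauser conjectured in 1992 that the species with the larger ratio $\lambda_i=\beta_i/\delta_i$ excludes the other. We show that this fails for the nearest-neighbour process on $\ZZ$, for every pair of distinct death rates. For large ratios, the two regimes of exclusion are separated by
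$\lambda_1=\lambda_2-\kappa\lambda_2^{-3}+O(\lambda_2^{-4})$,
where $\kappa$ is explicit and has the sign of $\delta_1-\delta_2$. Thus the shorter-lived species wins in the critical case $\lambda_1=\lambda_2$, and still wins with a slightly smaller ratio. The proof averages the drift of the interface between the species against its occupation measures. It also gives counterexamples in every dimension, with anisotropic dispersal.
\end{abstract}

\section{Introduction}

A classical rule of ecology says that, among species limited by one resource, the winner is the one that can maintain itself at the lowest level of that resource. When the resource is space, the basic stochastic model is the multitype contact process of Neuhauser \cite{N92}. An individual of type $i\in\{1,2\}$ dies at rate $\delta_i$ and gives birth onto each vacant neighbouring site at rate $\beta_i$. Put $\lambda_i=\beta_i/\delta_i$. In the mean-field equations, the invasion rate of type 1 at the equilibrium of type 2 is $\delta_1(\lambda_1/\lambda_2-1)$, so the rule selects the larger ratio.

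In \cite{N92}, this prediction was proved on the lattice when $\delta_1=\delta_2$, and it was conjectured for arbitrary death rates. The conjecture is one of the open problems of Durrett's survey \cite{D09}. For equal death rates much more is now known, including a complete convergence theorem \cite{MBV19} and the behaviour of the interface between two identical species on the line \cite{V10,MV16}. These works trace ancestors backwards in time, which requires that deaths do not depend on the type. For unequal death rates, monotonicity covers the case where one type is better in both rates, and Stover \cite{S20} gave a sufficient condition for the survival of one type. The case $\lambda_1=\lambda_2$ has been studied in finite well-mixed populations \cite{PQ07} and by simulation on finite lattices, where an advantage for the slower species was reported in small systems \cite{OD17}. To our knowledge, for a fixed neighbourhood and $\delta_1\ne\delta_2$, no theorem has decided the competition of two supercritical species near the line $\lambda_1=\lambda_2$.

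This paper decides it on $\ZZ$ for large ratios, and shows that the conjecture is false. The line $\lambda_1=\lambda_2$ is a critical case, since the invasion rates vanish there. We approach it with the idea of Nguyen and Strickler \cite{NS20}, who work in the framework of Bena\"im \cite{B18}. They write a growth rate as the average $\mu H$ of $H=\LL V$ under a limit $\mu$ of occupation measures, use the identities $\mu\LL F=0$, and settle the critical case through a strict inequality between two averages. Here $V$ is the position of the interface, and the two averages are those of the gap behind the leading individual of each species. In \cite{NS20} the strict inequality comes from monotonicity. We obtain it by an expansion in the death rate, a device used formally for the one-type process in \cite{DJ91}. The two gaps agree to third order in $1/\lambda$ and differ at fourth order. The estimate is stable enough to apply to occupation measures over a finite time, so it can be fed into a block construction in the manner of Bramson and Durrett \cite{BD88}.

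Section 2 states the main theorem and proves the estimate on the averaged drift. Section 3 applies it to the growth of a patch, to competition on the line and to higher dimensions.

\section{Notations and results}

The process $(\xi_t)_{t\ge0}$ takes values in $\{0,1,2\}^{\ZZ}$, where $0$ denotes a vacant site. We build it from independent Poisson processes. For each ordered pair of neighbours $(x,y)$, $i$-arrows from $x$ to $y$ occur at rate $\beta_i$. They turn $y$ into state $i$ if $x$ is in state $i$ and $y$ is vacant. At each site, $i$-death marks occur at rate $\delta_i$. They vacate the site if it is in state $i$.

Order the states by $2\prec0\prec1$, and configurations coordinatewise. Every arrow and every mark acts as an increasing map, and a 1-arrow can only raise the configuration. Hence $\xi_t$ is increasing in $\xi_0$ and in $\beta_1$.

\begin{definition}
Type $i$ \emph{excludes} type $j$ if the following holds for every initial configuration with infinitely many sites of type $i$ and every $x\in\ZZ$: almost surely $\xi_t(x)\neq j$ for all large $t$, and $\liminf_{t\to\infty}\PP(\xi_t(x)=i)>0$.
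\end{definition}

For $p\in(0,1)$ and $q=1-p$, set
\[
\kappa(p)=\frac{3(p-q)(5+28pq)}{64(3+4pq)^2}.
\]
This number has the sign of $p-q$, and $|\kappa(p)|\le1/16$.

\begin{theorem}\label{thm}
Let $\delta_1,\delta_2>0$ and $\kappa=\kappa(\delta_1/(\delta_1+\delta_2))$. There are constants $C_*$ and $\lambda_*$ such that, for all $\lambda_2\ge\lambda_*$:
\begin{enumerate}
\item If $\lambda_1\ge\lambda_2-\kappa\lambda_2^{-3}+C_*\lambda_2^{-4}$, then type 1 excludes type 2.
\item If $\lambda_1\le\lambda_2-\kappa\lambda_2^{-3}-C_*\lambda_2^{-4}$, then type 2 excludes type 1.
\end{enumerate}
\end{theorem}

The theorem is proved in Subsection \ref{sub:line}. It has the following immediate consequence.

\begin{corollary}
If $\delta_1>\delta_2$ and $\lambda_2$ is large enough, type 1 excludes type 2 whenever $\lambda_1\ge\lambda_2-\frac12\kappa\lambda_2^{-3}$. In particular, Neuhauser's conjecture fails for every pair of distinct death rates.
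\end{corollary}

For example, $\kappa=41/2400$ when $\delta_1=3\delta_2$. In the proofs, the unit of time is chosen so that $\beta_1+\beta_2=1$, and we work under the next assumption.

\begin{hypothesis}\label{hyp}
For some $c_0>0$ and $\eps\in(0,1)$, the rates are
\[
\beta_1=p,\qquad \beta_2=q,\qquad \delta_1=p\eps_1,\qquad \delta_2=q\eps_2,
\]
where $p+q=1$, $\min(p,q)\ge c_0$ and $|\eps_i-\eps|\le\eps^5$ for $i=1,2$.
\end{hypothesis}

Constants denoted by $C$ depend only on $c_0$ and may change from line to line. We set
\begin{equation}\label{eq:v}
v=pq\left(\eps_2-\eps_1+\kappa(p)\eps^5\right).
\end{equation}
Note that $|v|\le\eps^5$, and that exchanging the types turns $v$ into $-v$.

Consider a configuration with the 1's on the left and the 2's on the right. Let $X$ be the rightmost 1 and $Y$ the leftmost 2. The \emph{state of the interface} is $\omega=(K,\zeta_1,\zeta_2)$, where
\[
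K=Y-X-1,\quad \zeta_1=\{x\ge1:\xi(X-x)=0\},\quad \zeta_2=\{x\ge1:\xi(Y+x)=0\}.
\]
The gap behind the leader of type $i$ is $n_i=\max\{j\ge0:\{1,\dots,j\}\subset\zeta_i\}$. The generator of the interface is $\LL=p\LL_1+q\LL_2$, where $\LL_i$ describes four kinds of transitions:
\begin{itemize}
\item each $x\in\zeta_i$ is removed at rate $\#\{y=x\pm1:y\notin\zeta_i\}$ (note that $0\notin\zeta_i$);
\item each $x\ge1$ outside $\zeta_i$ is added at rate $\eps_i$;
\item if $K\ge1$, the leader \emph{advances} at rate 1: $(K,\zeta_i)$ becomes $(K-1,\zeta_i+1)$;
\item the leader dies at rate $\eps_i$: $(K,\zeta_i)$ becomes $(K+n_i+1,\{x\ge1:x+n_i+1\in\zeta_i\})$.
\end{itemize}
We measure the position of the interface by $V=qX+pY$. The advances of the two leaders cancel in the drift of $V$, which is therefore
\begin{equation}\label{eq:H}
H=\LL V=pq\left[\eps_2(1+n_2)-\eps_1(1+n_1)\right].
\end{equation}

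A state is \emph{dense} if $K<30$ and neither $\zeta_1$ nor $\zeta_2$ contains 30 consecutive integers. A function is \emph{$r$-local} if it depends only on $\min(K,60)$, $\zeta_1\cap[1,r]$ and $\zeta_2\cap[1,r]$. One transition from a dense state leaves $K<60$, so the truncation of $K$ has no effect on $\LL F$ at dense states, and we do not write it. For a probability measure $\mu$ on the dense states, we define its defect of invariance by
\[
\eta_r(\mu)=\sup\{|\mu\LL F| : F\text{ is $r$-local},\ |F|\le1\}.
\]

\begin{proposition}\label{prop}
There are an integer $r$ and a constant $C$ such that, under Assumption \ref{hyp}, every probability measure $\mu$ on the dense states satisfies
\[
|\mu H-v|\le C\left(\eps^6+\eta_r(\mu)\right).
\]
\end{proposition}

The proof uses a finite list of local functions, which depends neither on the rates nor on $\mu$. We take $r$ so large that all of them are $r$-local. We write $O_k$ for a quantity bounded in absolute value by $C(\eps^k+\eta_r(\mu))$. Thus $\eps O_k=O_{k+1}$, and $\mu\LL F=O_k$ for every $k$ and every $F$ in the list.

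Fix one type $i$. Write $\zeta$ and $n$ for $\zeta_i$ and $n_i$, let $s=\beta_i$, and put a bar on the corresponding objects for the other type, so that $\bar s=1-s$. For $k\ge0$ and a finite set $A$, let
\[
I_k=\one_{\{K\ge k\}},\qquad \chi_A=\one_{\{A\subset\zeta\}}.
\]
In particular $\chi_A=0$ if $0\in A$. The value of $\chi_A$ just after the death of the leader is
\begin{equation}\label{eq:prime}
\chi_A'=\sum_{j=0}^{29}\left(\chi_{\{1,\dots,j\}}-\chi_{\{1,\dots,j+1\}}\right)\chi_{A+j+1}.
\end{equation}
For finite $A,B\subset\{1,2,\dots\}$, we call $F=I_k\chi_A\bar\chi_B$ a \emph{monomial} of degree $k+|A|+|B|$. The four transitions give
\begin{equation}\label{eq:gen}
\begin{aligned}
\LL_iF=\bar\chi_B\Big\{&I_k\sum_{x\in A}\ \sum_{y=x\pm1}\left(\chi_{A\cup\{y\}}-\chi_A\right)+I_{k+1}\chi_{A-1}-I_{\max(k,1)}\chi_A\\
&+\eps_i\Big[I_k\sum_{x\in A}\chi_{A\setminus\{x\}}+\one_{\{K+n+1\ge k\}}\chi_A'-(|A|+1)I_k\chi_A\Big]\Big\}.
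\end{aligned}
\end{equation}
Define $w_0=u_0=1$ and, for $m\ge1$,
\begin{equation}\label{eq:rec}
2w_m=\sum_{j=0}^{m-1}w_jw_{m-1-j},\qquad u_m=\sum_{j=0}^{m-1}w_ju_{m-1-j}.
\end{equation}
Then $(w_1,w_2,w_3,w_4)=(\frac12,\frac12,\frac58,\frac78)$ and $(u_1,u_2,u_3)=(1,\frac32,\frac52)$. A \emph{run} of $A$ is a maximal set of consecutive integers in $A$. If the runs of $A$ have lengths $m_1,\dots,m_R$, we set $R(A)=R$ and $w(A)=w_{m_1}\cdots w_{m_R}$.

\begin{lemma}\label{lem}
Let $F=I_k\chi_A\bar\chi_B$ be a fixed monomial of degree $D$. Then $\mu F=O_D$, and if $D\le4$,
\[
\mu F=u_k\,w(A)\,w(B)\,\eps^D+O_{D+1}.
\]
\end{lemma}

\begin{proof}
For a fixed integer $\rho$, let $N_\rho=K+|\zeta_1\cap[1,\rho]|+|\zeta_2\cap[1,\rho]|$. No birth increases $N_\rho$. If $N_\rho\ge1$, it decreases at rate at least $c_0$, through an advance or through the removal of the smallest element of $\zeta_1$ or $\zeta_2$. The deaths that change $N_\rho$ have total rate at most $2(\rho+1)\eps$. After any of them, $N_\rho$ is at most the previous value of $N_{\rho+30}+1$. Hence, on dense states and for $D\ge1$,
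\[
\LL\,(N_\rho-D+1)_+\le-c_0\one_{\{N_\rho\ge D\}}+C\eps\one_{\{N_{\rho+30}\ge D-1\}}.
\]
Integrating against $\mu$, we get $\mu(N_\rho\ge D)=O_D$ by induction on $D$. This gives the first claim, since $F\le\one_{\{N_\rho\ge D\}}$ when $A\cup B\subset[1,\rho]$.

The second claim is trivial for $D=0$, and we argue by induction. By the first claim, \eqref{eq:prime} and \eqref{eq:gen},
\begin{align*}
\mu\LL_iF={}&-\left(2R(A)+\one_{\{k\ge1\}}\right)\mu F+\eps\sum_{x\in A}\mu\left(I_k\chi_{A\setminus\{x\}}\bar\chi_B\right)\\
&+\eps\sum_{j=0}^{k-1}\mu\left(I_{k-1-j}\,\chi_{\{1,\dots,j\}\cup(A+j+1)}\,\bar\chi_B\right)+O_{D+1}.
\end{align*}
The monomials in the two sums have degree $D-1$. By \eqref{eq:rec}, $\sum_{x\in A}w(A\setminus\{x\})=2R(A)w(A)$. Moreover $w(\{1,\dots,j\}\cup(A+j+1))=w_jw(A)$. The induction hypothesis and the recursion for $u_k$ then give
\[
\mu\LL_iF=-\left(2R(A)+\one_{\{k\ge1\}}\right)\left(\mu F-u_kw(A)w(B)\eps^D\right)+O_{D+1}.
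\]
The same holds for the other type, with $R(B)$ in place of $R(A)$. Since $D\ge1$, one of the two prefactors is at least 1 in absolute value. The claim follows from $\mu\LL F=O_{D+1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
We write sets as strings, such as $13$ for $\{1,3\}$, and put
\[
a_k=\mu I_k,\qquad \av{A}=\mu\chi_A,\qquad \av{A}_k=\mu(I_k\chi_A),\qquad \av{A}'=\mu\chi'_A .
\]

\medskip\noindent\emph{Step 1: the equations.}
Only type $i$ acts on $\chi_A$. So \eqref{eq:gen} gives the following identities, each up to $O_5$, with $x\in\{2,3\}$ in the second:
\begin{align}
(2+2\eps)\av{1}&=\av{12}-\av{1}_1+\eps\left(1+\av{1}'\right),\label{e1}\\
(2+2\eps)\av{x}&=\av{x-1,x}+\av{x,x+1}+\av{x-1}_1-\av{x}_1+\eps\left(1+\av{x}'\right),\label{ex}\\
(2+3\eps)\av{12}&=\av{123}-\av{12}_1+\eps\left(\av{1}+\av{2}+\av{12}'\right),\label{e12}\\
(2+3\eps)\av{23}&=\av{123}+\av{234}+\av{12}_1-\av{23}_1+\eps\left(\av{2}+\av{3}+\av{23}'\right),\label{e23}\\
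(4+3\eps)\av{13}&=2\av{123}+\av{134}-\av{13}_1+\eps\left(\av{1}+\av{3}+\av{13}'\right),\label{e13}\\
(2+4\eps)\av{123}&=\av{1234}-\av{123}_1+\eps\left(\av{12}+\av{13}+\av{23}+\av{123}'\right).\label{e123}
\end{align}
Both types act on $F=I_k\chi_A$ when $k\ge1$. We then get $sP+\bar sQ=O_5$, where $P$ comes from type $i$ and $Q$ from the other type. For $F=I_1\chi_1$, $I_1\chi_2$, $I_1\chi_{12}$ and $I_2\chi_1$, these pairs are respectively
\begin{align}
&\begin{cases}
P=(3+2\eps)\av{1}_1-\av{12}_1-\eps\left(a_1+\av{1}'\right),\\
Q=(1+\eps)\av{1}_1-\av{1}_2-\eps\av{1},
\end{cases}\label{m1}\\
&\begin{cases}
P=(3+2\eps)\av{2}_1-\av{12}_1-\av{23}_1-\av{1}_2-\eps\left(a_1+\av{2}'\right),\\
Q=(1+\eps)\av{2}_1-\av{2}_2-\eps\av{2},
\end{cases}\label{m2}\\
&\begin{cases}
P=(3+3\eps)\av{12}_1-\av{123}_1-\eps\left(\av{1}_1+\av{2}_1+\av{12}'\right),\\
Q=(1+\eps)\av{12}_1-\av{12}_2-\eps\av{12},
\end{cases}\label{m3}\\
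&\begin{cases}
P=(3+2\eps)\av{1}_2-\av{12}_2-\eps\left(a_2+y\right),\\
Q=(1+\eps)\av{1}_2-\av{1}_3-\eps z,
\end{cases}\label{m4}
\end{align}
where $y=\mu(\one_{\{K+n\ge1\}}\chi_1')$ and $z=\mu(\one_{\{K+\bar n\ge1\}}\chi_1)$. By \eqref{eq:prime} and Lemma \ref{lem}, $\av{A}'$ has the same leading term as $\av{A}$, and
\begin{equation}\label{eq:aux}
\begin{aligned}
\av{1}'&=\av{2}-\av{12}+\av{13}-\av{123}+\av{124}+O_4,\\
\av{2}'&=\av{3}-\av{13}+\av{14}+O_3,\\
\av{12}'&=\av{23}-\av{123}+\av{134}+O_4,\\
y&=\av{2}_1-\av{12}_1+\av{13}-\av{123}+\av{124}+O_4,\\
z&=\av{1}_1+\mu(\chi_1\bar\chi_1)-\mu(I_1\chi_1\bar\chi_1).
\end{aligned}
\end{equation}
We now solve these equations order by order. A term for which no finer expansion has yet been found is replaced by its leading term, given by Lemma \ref{lem}.

\medskip\noindent\emph{Step 2: second order.}
From \eqref{e1}, \eqref{ex} and \eqref{eq:aux} we get, up to $O_3$,
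\[
\av{1}=\tfrac12\eps-\tfrac14\eps^2,\qquad \av{2}=\av{3}=\av{2}'=\tfrac12\eps+\tfrac14\eps^2,\qquad \av{1}'=\tfrac12\eps .
\]
Since $n=\sum_{j=1}^{29}\chi_{\{1,\dots,j\}}$, both types satisfy $\mu n=\frac12\eps+\frac14\eps^2+O_3$. Next,
\[
\LL K=-I_1+p\eps_1(1+n_1)+q\eps_2(1+n_2),\qquad \LL I_1=I_2-I_1+(p\eps_1+q\eps_2)(1-I_1).
\]
Integrating these two identities gives
\[
a_1=\eps+\tfrac12\eps^2+\tfrac14\eps^3+O_4,\qquad a_2=\tfrac32\eps^2+\tfrac34\eps^3+O_4 .
\]

\medskip\noindent\emph{Step 3: third order.}
All equalities in this step hold up to $O_4$. Equations \eqref{e12}--\eqref{e13} give
\[
\av{12}=\tfrac12\eps^2-\tfrac7{16}\eps^3,\qquad \av{23}=\tfrac12\eps^2+\tfrac38\eps^3,\qquad \av{13}=\tfrac14\eps^2+\tfrac3{16}\eps^3 .
\]
In \eqref{m1} we find $Q=\av{1}_1-\frac12\eps^2$, and in \eqref{m2} we find $Q=\av{2}_1-\frac12\eps^2-\frac12\eps^3$. In both cases $P=3Q$. Therefore
\[
\av{1}_1=\tfrac12\eps^2,\qquad \av{2}_1=\tfrac12\eps^2+\tfrac12\eps^3 .
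\]
For $F=\chi_1\bar\chi_1$, formula \eqref{eq:gen} gives, for either type,
\[
-\mu\LL_iF=(2+2\eps)\mu F-\mu(\chi_{12}\bar\chi_1)+\mu(I_1F)-\eps\mu\left((1+\chi_1')\bar\chi_1\right)=2\mu F-\tfrac12\eps^2+\tfrac12\eps^3 .
\]
Hence $\mu(\chi_1\bar\chi_1)=\frac14\eps^2-\frac14\eps^3$. Returning to \eqref{e1} and \eqref{ex}, we obtain
\[
\av{1}=\tfrac12\eps-\tfrac14\eps^2+\tfrac1{32}\eps^3,\qquad \av{2}=\tfrac12\eps+\tfrac14\eps^2-\tfrac{13}{32}\eps^3 ,
\]
and then \eqref{eq:aux} gives
\[
\av{1}'=\tfrac12\eps-\tfrac5{32}\eps^3,\quad \av{12}'=\tfrac12\eps^2,\quad y=\tfrac34\eps^2-\tfrac3{16}\eps^3,\quad z=\tfrac34\eps^2-\tfrac12\eps^3 .
\]
So far, no coefficient depends on $s$.

\medskip\noindent\emph{Step 4: fourth order.}
All expansions in this step hold up to $O_5$. Set
\[
\sigma=3s+\bar s=1+2s,\qquad \theta=\frac{3s}{16\sigma}.
\]
The pairs \eqref{m3} and \eqref{m4} become
\begin{align*}
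P&=3\av{12}_1-\tfrac32\eps^3+\tfrac38\eps^4,& Q&=\av{12}_1-\tfrac12\eps^3+\tfrac3{16}\eps^4,\\
P&=3\av{1}_2-\tfrac94\eps^3+\tfrac3{16}\eps^4,& Q&=\av{1}_2-\tfrac34\eps^3 .
\end{align*}
Thus $P=3Q-\frac3{16}\eps^4$ in the first case and $P=3Q+\frac3{16}\eps^4$ in the second. From $sP+\bar sQ=0$ we get
\[
\av{12}_1=\tfrac12\eps^3+\left(\theta-\tfrac3{16}\right)\eps^4,\qquad \av{1}_2=\tfrac34\eps^3-\theta\eps^4 .
\]
The pair \eqref{m1} now reads
\[
P=3\av{1}_1-\tfrac32\eps^2+\left(\tfrac3{32}-\theta\right)\eps^4,\qquad Q=\av{1}_1-\tfrac12\eps^2+\left(\theta-\tfrac1{32}\right)\eps^4 .
\]
Using $s-\bar s=\sigma-2$ and $\frac3{16}s=\sigma\theta$, we deduce
\[
\av{1}_1=\tfrac12\eps^2+\left(\tfrac1{32}-\tfrac{2\theta}{\sigma}\right)\eps^4 .
\]
We have $\av{1234}=\frac78\eps^4$. Equations \eqref{e123}, \eqref{e12} and \eqref{e1}, in this order, give
\begin{align*}
\av{123}&=\tfrac58\eps^3-\tfrac34\eps^4,\\
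\av{12}&=\tfrac12\eps^2-\tfrac7{16}\eps^3+\left(\tfrac3{16}-\tfrac\theta2\right)\eps^4,\\
\av{1}&=\tfrac12\eps-\tfrac14\eps^2+\tfrac1{32}\eps^3+\left(-\tfrac1{32}-\tfrac\theta4+\tfrac\theta\sigma\right)\eps^4 .
\end{align*}

\medskip\noindent\emph{Step 5: comparison of the two gaps.}
Adding the last four expansions, we find
\begin{equation}\label{eq:gap}
\mu n=\frac\eps2+\frac{\eps^2}4+\frac{7\eps^3}{32}+\left(\frac9{32}-\Phi(s)\right)\eps^4+O_5,
\end{equation}
where
\[
\Phi(s)=\theta\left(\frac34-\frac1\sigma\right)=\frac3{64}\left(\frac32-\frac7{2\sigma}+\frac2{\sigma^2}\right).
\]
The values of $\sigma$ for the two types have sum $4$, difference $2(p-q)$ and product $3+4pq$. Hence
\[
\Phi(p)-\Phi(q)=\frac{3}{64}\cdot2(p-q)\left(\frac7{2(3+4pq)}-\frac8{(3+4pq)^2}\right)=\kappa(p).
\]
This shows that $\mu n_2-\mu n_1=\kappa(p)\eps^4+O_5$. Since $(\eps_i-\eps)\mu n_i=O_6$, formula \eqref{eq:H} gives $\mu H=v+O_6$.
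\end{proof}

\begin{remark}
Formula \eqref{eq:gap} can be checked at the formal value $s=1$. The other type is then a fixed wall, and $a_1=\eps(1+\mu n)$ is the probability that the end site of a half-line is vacant for the one-type process. Formula \eqref{eq:gap} predicts $\eps+\frac12\eps^2+\frac14\eps^3+\frac7{32}\eps^4+\frac{49}{192}\eps^5$. The stationary equations of the half-line process, written in the fixed frame, give the same five coefficients. This check is not used below.
\end{remark}

\section{Applications}

We now turn the sign of $v$ into statements on the long-term behaviour of the populations.

\subsection{Growth of a patch}

Under Assumption \ref{hyp} with $v>0$, set
\[
T=\eps^{-13},\qquad \ell=\lfloor vT/4\rfloor .
\]
An interval of $\ZZ$ is \emph{good} for a configuration if it contains no 2, and any 30 consecutive sites in it include at most 15 vacant ones. This property is increasing for the order $\prec$.

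\begin{proposition}\label{prop:block}
There are constants $C_1$, $C$ and $\eps_0>0$, depending only on $c_0$, with the following property. Suppose that Assumption \ref{hyp} holds with $\eps\le\eps_0$ and $v\ge C_1\eps^6$, and that $[-\ell,\ell]$ is good for $\xi_0$. Then there is an event $G$ of probability at least $1-C\eps$ on which
\begin{enumerate}
\item $[-3\ell,3\ell]$ is good for $\xi_T$;
\item $[-7\ell,7\ell]$ contains a 1 at every time in $[0,T]$.
\end{enumerate}
Given $\xi_0$, the event $G$ is determined by the marks in, and the arrows pointing into, $[-7\ell,7\ell]\times[0,T]$.
\end{proposition}

\begin{proof}
We shall take $C_1\ge20$, so that $C_1\eps^{-7}/5\le\ell\le\eps^{-8}$. We introduce an intermediate process $\xi^*$. It starts from $\xi_0$ on $[-\ell,\ell]$ and from 2 elsewhere. The sites outside $[-7\ell,7\ell]$ are frozen in state 2, and the other sites follow the arrows and marks. By monotonicity $\xi^*_t\preceq\xi_t$, so it is enough to prove the two assertions for $\xi^*$. Since offspring are placed next to their parent, $\xi^*_t$ never has a 2 between two 1's.

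We first control the vacant sites. Let $J$ be a set of 30 consecutive sites, $N_t$ its number of vacant sites in $\xi_t^*$, and $\tau_J$ the first time at which $N_t=30$. We have $N_0\le15$. The process $N_t$ increases by one at rate at most $60\eps$. When $0<N_t<30$, it decreases by one at rate at least $c_0$. Let $b=c_0/(240\eps)$, which is at least 2 for small $\eps$. Before $\tau_J$, the drift of $b^{N_t}$ is at most $\frac{c_0}2-\frac{c_0}4b^{N_t}$. Dynkin's formula, applied to $b^{N_t}$ and to $e^{c_0t/4}(b^{N_t}-2)$, gives
\[
b^{30}\,\PP(\tau_J\le T)\le b^{15}+T,\qquad b^{16}\,\PP(\tau_J>T,\ N_T\ge16)\le2+b^{15}e^{-c_0T/4}.
\]
Both probabilities are at most $C\eps^{15}$, and at most $C\eps^{-8}$ sets $J$ meet $[-7\ell,7\ell]$. Thus, with probability at least $1-C\eps$,
\begin{equation}\label{eq:vac}
\tau_J>T\quad\text{and}\quad N_T\le15\qquad\text{for every }J.
\end{equation}

We now follow the two ends of the patch. Let $X_t$ and $X_t^-$ be the rightmost and leftmost 1 of $\xi_t^*$, and $Y_t$ the first occupied site to the right of $X_t$. Define $\omega_t$ and $V_t$ from $X_t$ and $Y_t$ as in Section 2. Let $\tau$ be the first time at which 30 consecutive sites are vacant, or one of $X_t$ and $-X_t^-$ leaves $(\ell/2,6\ell)$.

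For small $\eps$ we have $\ell\ge r+100$. Before $\tau$, the state $\omega_t$ is dense, and the interface is further than $r+30$ from the left end of the patch and from the frozen sites. Hence, for $r$-local $F$, the processes
\[
F(\omega_t)-F(\omega_0)-\int_0^t\LL F(\omega_u)\,du,\qquad V_t-V_0-\int_0^tH(\omega_u)\,du,
\]
stopped at $\tau$, are martingales. Let $F$ range over the finitely many indicator functions that span the $r$-local functions. The jump sizes and jump rates are bounded by $C$, so each martingale has variance at most $CT$ at time $T$. By Doob's inequality, with probability at least $1-CT\eps^{14}=1-C\eps$, all of them are bounded by $\eps^{-7}$ on $[0,T\wedge\tau]$.

On this event, for $0<t\le T\wedge\tau$, the occupation measure $\Pi_t=\frac1t\int_0^t\delta_{\omega_u}du$ is carried by the dense states and satisfies $\eta_r(\Pi_t)\le C\eps^{-7}/t$. Proposition \ref{prop} yields
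\[
|V_t-V_0-vt|\le\eps^{-7}+t\,|\Pi_tH-v|\le C\left(\eps^{-7}+\eps^6T\right)\le C\eps^{-7}.
\]
Since $|V_t-X_t|\le60$ and $|X_0-\ell|\le30$, we get $|X_t-\ell-vt|\le C_2\eps^{-7}$, where $C_2\ge1$ does not depend on $C_1$. Choose $C_1=20C_2$. Then
\begin{equation}\label{eq:front}
|X_t-\ell-vt|\le\ell/4\qquad\text{for all }t\le T\wedge\tau .
\end{equation}
By reflection, the same bound holds for $-X_t^-$ with probability at least $1-C\eps$.

Let $G$ be the event that \eqref{eq:vac} and both versions of \eqref{eq:front} hold. As $4\ell\le vT<4\ell+4$, none of the conditions that define $\tau$ is met at time $T\wedge\tau$ on $G$. So $\tau>T$, which gives the second assertion. Moreover $X_T>3\ell$ and $X_T^-<-3\ell$, and there is no 2 between these two sites. Together with \eqref{eq:vac}, this gives the first assertion.
\end{proof}

\subsection{Competition on the line}\label{sub:line}

We use three standard results. Consider the sites $(m,j)\in\ZZ^2$ with $j\ge0$ and $m+j$ even, with oriented edges from $(m,j)$ to $(m\pm1,j+1)$. Given a set of open sites, let $W_j$ be the set of $m$ such that an oriented path of open sites joins $(0,0)$ to $(m,j)$, endpoints included.
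\begin{description}
\item[(a)] A family of Bernoulli variables indexed by $\ZZ$, with a fixed range of dependence and means close enough to 1, dominates an i.i.d.\ family of any prescribed mean less than 1 \cite{LSS97}.
\item[(b)] Suppose that sites are open independently with probability close enough to 1. Then with positive probability $W_j\neq\emptyset$ for all $j$, $\max W_j\to\infty$ and $\min W_j\to-\infty$. Moreover, $\inf_j\PP(0\in W_{2j})>0$ \cite{D84,L99}.
\item[(c)] The one-type contact process on $\ZZ$ with a large enough ratio of birth rate to death rate, started from an infinite set, converges in law to an invariant measure of positive density \cite{L99}.
\end{description}

\begin{proposition}\label{prop:excl}
Under Assumption \ref{hyp}, if $v\ge C_1\eps^6$ and $\eps$ is small enough in terms of $c_0$, then type 1 excludes type 2.
\end{proposition}

\begin{proof}
Let $\Lambda_m=[(2m-1)\ell,(2m+1)\ell]$. Declare $(m,j)$ closed if $\Lambda_m$ is good for $\xi_{jT}$ and the corresponding translate of the event $G$ fails. Otherwise declare it open. Conditionally on the past at time $jT$, each site of row $j$ is open with probability at least $1-C\eps$. Sets of sites of this row at distance more than 7 are conditionally independent, because they use disjoint Poisson processes. Applying (a) row by row, we see that for small $\eps$ the open sites dominate an independent field to which (b) applies. We define $W_j$ from that field. If $\Lambda_0$ is good for $\xi_0$, then by induction on $j$,
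\begin{equation}\label{eq:wet}
m\in W_j\quad\Longrightarrow\quad\Lambda_m\text{ is good for }\xi_{jT}\text{ and the translate of $G$ occurs}.
\end{equation}

Let $E$ be the event that every site is free of type 2 from some time on. Start first with 1's on $\Lambda_0$ and 2's elsewhere. Then there is never a 2 between two 1's. If $W_j\ne\emptyset$, then by \eqref{eq:wet} there are 1's within distance $7\ell$ of both $2\ell\min W_j$ and $2\ell\max W_j$ throughout $[jT,(j+1)T]$. Hence $E$ has positive probability by (b).

By monotonicity and translation invariance, the same lower bound on $\PP_\xi(E)$ holds for every configuration $\xi$ with $2\ell+1$ consecutive 1's. From any configuration that contains a 1, such an interval is present at time 1 with probability bounded below. So there is $c>0$ such that $\PP_\xi(E)\ge c$ whenever $\xi$ contains a 1.

Now let $\xi_0$ have infinitely many 1's. Almost surely there are 1's at all times, since in any bounded time interval some of the initial 1's meet no death mark. By the Markov property and L\'evy's zero-one law,
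\[
\one_E=\lim_{j\to\infty}\PP_{\xi_j}(E)\ge c\qquad\text{almost surely},
\]
so $E$ has probability one. Finally, the set of occupied sites dominates a one-type contact process with birth rate $c_0$ and death rate $2\eps$. By (c), $\liminf_t\PP(\xi_t(x)\ne0)>0$. Since $\PP(\xi_t(x)=2)\to0$, this gives $\liminf_t\PP(\xi_t(x)=1)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
Take $c_0=\min(\delta_1,\delta_2)/(2\delta_1+2\delta_2)$ and $C_*=4C_1/c_0$. By monotonicity in $\beta_1$, it is enough to treat the two values
\[
\lambda_1=\lambda_2-\kappa\lambda_2^{-3}\pm C_*\lambda_2^{-4}.
\]
Divide all rates by $\beta_1+\beta_2$, and set $\eps=\eps_2=1/\lambda_2$ and $\eps_1=1/\lambda_1$. As $\lambda_2\to\infty$,
\[
\eps_1=\eps+\kappa\eps^5\mp C_*\eps^6+O(\eps^9),\qquad p=\frac{\delta_1}{\delta_1+\delta_2}+O(\eps^4).
\]
So Assumption \ref{hyp} holds for large $\lambda_2$, and \eqref{eq:v} gives $v=\pm pq\,C_*\eps^6+O(\eps^9)$, with $pq\ge c_0/2$. For the upper sign, $v\ge C_1\eps^6$ and Proposition \ref{prop:excl} applies. For the lower sign, $-v\ge C_1\eps^6$ and it applies after exchanging the types.
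\end{proof}

\subsection{Anisotropic dispersal in any dimension}

The conjecture also fails when individuals can jump over each other. Let $d\ge1$ and let $e_1$ be the first basis vector of $\ZZ^d$. Consider the process on $\ZZ^d$ in which an individual of type $i$ at $x$ dies at rate $\delta_i$ and gives birth onto a vacant site $y$ at rate $\beta_i\phi(y-x)$. The kernel $\phi\ge0$ is finitely supported and is the same for both types. It may be symmetric and irreducible.

\begin{proposition}
Let $\delta_1>\delta_2$, let $\lambda_2$ be large enough, and let $\lambda_1=\lambda_2-\frac12\kappa\lambda_2^{-3}<\lambda_2$. There is $\gamma>0$ such that, if
\[
\phi(\pm e_1)=1\qquad\text{and}\qquad\sum_{x\ne\pm e_1}\phi(x)\le\gamma,
\]
then $\limsup_{t\to\infty}\PP(\xi_t(0)=1)>0$ for every i.i.d.\ initial configuration with a positive density of 1's.
\end{proposition}

\begin{proof}
Normalise the rates as in the previous proof. Then $v=\frac12pq\kappa\eps^5+O(\eps^9)\ge C_1\eps^6$. Identify $\ZZ$ with the axis $\ZZ e_1$. Call an arrow exceptional if its displacement is not $\pm e_1$. Exceptional arrows point to a given site at total rate at most $\gamma$.

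Add to the event $G$ the requirement that no exceptional arrow points into $[-7\ell,7\ell]\times[0,T]$. With $\gamma=\eps/((14\ell+1)T)$, the new event still has probability at least $1-C\eps$. On it, the comparison $\xi_t^*\preceq\xi_t$ holds on the axis up to time $T$. Thus Proposition \ref{prop:block} and \eqref{eq:wet} remain valid.

The interval $\Lambda_0$ is good for $\xi_0$ with positive probability. By (b), it is good for $\xi_{2jT}$ with probability bounded below uniformly in $j$. A good interval $\Lambda_0$ contains a 1, so translation invariance gives $\inf_j\PP(\xi_{2jT}(0)=1)>0$.
\end{proof}

\section{Conclusion}

The ratio of birth rate to death rate does not determine the winner in the multitype contact process. On the line, at equal and large ratios, the shorter-lived species leaves a slightly smaller gap behind its leader. It therefore loses less ground when the leader dies, and this is enough for it to exclude its competitor. The advantage corresponds to a relative change of only $\kappa\lambda^{-4}$ in the ratio, so in this regime the conjectured boundary is a very accurate approximation of the true one.

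Several questions are not answered here. Theorem \ref{thm} leaves a window of width $O(\lambda_2^{-4})$, and it says nothing about ratios close to the survival threshold. We do not know whether the shorter-lived species wins at every common supercritical ratio. In dimension $d\ge2$, our counterexamples need strongly anisotropic dispersal, and the isotropic nearest-neighbour model is not covered.

\end{document}
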